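\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm (\alph{enumi})}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\ga}{\mathfrak{a}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{center}
{\Large\bf Weyl's law for the Dirichlet-to-Neumann operator\\[2mm]
on domains with fractal boundary}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\Omega$ be a bounded non-tangentially accessible domain in $\R^d$ with $d\ge3$, and let $N(\lambda)$ be the eigenvalue counting function of the Dirichlet-to-Neumann operator on the $L_2$-space of harmonic measure. The boundary need not be rectifiable and may have dimension larger than $d-1$. We prove that $N(\lambda)/\lambda^{d-1}$ always has a limit in $(0,\infty]$. We characterise when the limit is finite and show that it is then given by Weyl's formula. The ball is the only minimiser of the limit for a given harmonic radius. On uniformly non-flat boundaries $N(\lambda)$ grows with an exponent strictly larger than $d-1$. As an application, the classical Weyl law for Steklov eigenvalues fails on the quasiconformal pseudospheres of Lewis and Vogel.
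\end{abstract}

\section{Introduction}

Weyl's law for the Steklov problem describes the large eigenvalues of
\[
\Delta u=0 \ \text{ on }\Omega,\qquad \partial_\nu u=\lambda\,\rho\,u\ \text{ on }\Gamma=\partial\Omega .
\]
If $\Omega\subset\R^d$ is bounded and smooth and $\rho$ is a positive weight, then the number $N(\lambda)$ of eigenvalues less than $\lambda$ satisfies
\begin{equation}\label{weyl}
\lim_{\lambda\to\infty}\frac{N(\lambda)}{\lambda^{d-1}}=c_d\int_\Gamma\rho^{d-1}\,d\sigma,
\qquad c_d=\frac{v_{d-1}}{(2\pi)^{d-1}} .
\end{equation}
Here $\sigma$ is the $(d-1)$-dimensional Hausdorff measure and $v_{d-1}$ is the volume of the unit ball in $\R^{d-1}$. The formula goes back to Sandgren \cite{San}. What remains of it on a rough boundary is an old problem, see \cite{Agr} and \cite{GP}. Karpukhin, Lagac\'e and Polterovich \cite{KLP} proved \eqref{weyl} for a large class of surfaces with rectifiable boundary, and Rozenblum \cite{Roz} proved it for Lipschitz domains in every dimension.

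A fractal boundary has no finite surface measure, but it does carry the harmonic measure $\omega$ with pole at a fixed point $o\in\Omega$. One then replaces $\rho\,d\sigma$ by $d\omega$ and obtains a Dirichlet-to-Neumann operator $\cn$ on $L_2(\Gamma,\omega)$. Its form was studied by Doob \cite{Doo}, and Kajino and Murugan \cite{KM} proved two-sided bounds for its heat kernel. For a planar Jordan domain the eigenvalues of $\cn$ are $0,2\pi,2\pi,4\pi,4\pi,\ldots$, by conformal invariance. For $d\ge3$ and non-rectifiable boundaries it was, as far as we know, open whether any form of Weyl's law holds, and even whether $N(\lambda)$ can grow more slowly than $\lambda^{d-1}$.

In this paper we answer both questions for all non-tangentially accessible (NTA) domains. This class contains the Lipschitz domains, the quasiballs and the snowflakes of Wolff. Let $N$ be the counting function of $\cn$ and set
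\begin{equation}\label{densities}
\theta(\xi)=\limsup_{r\downarrow0}\frac{\omega(B(\xi,r))}{v_{d-1}\,r^{d-1}},
\qquad
M(\xi)=\sup_{r>0}\frac{\omega(B(\xi,r))}{r^{d-1}}
\end{equation}
for all $\xi\in\Gamma$. We prove in Theorem~\ref{main} that
\[
\lim_{\lambda\to\infty}\frac{N(\lambda)}{\lambda^{d-1}}=
\begin{cases}
\displaystyle c_d\int_\Gamma\theta^{d-2}\,d\omega & \text{if }\displaystyle\int_\Gamma M^{d-2}\,d\omega<\infty,\\[10pt]
\infty&\text{otherwise.}
\end{cases}
\]
On a smooth boundary $\theta$ is the Poisson kernel and the first line is \eqref{weyl}. Moreover, the limit is never zero. It is at least the limit for the ball centred at $o$ with the same harmonic radius, and equality holds only for that ball.

The lower bound is a special feature of harmonic measure. For an Ahlfors regular measure of dimension $s>d-2$ the counting function has order $\lambda^{s/(s-d+2)}$, compare \cite{RT}. This is $o(\lambda^{d-1})$ if $s>d-1$. Wolff \cite{Wol} showed that harmonic measure can have dimension larger than $d-1$, so one might expect slow growth on his domains. In fact the limit above is infinite for them. We also show that $N(\lambda)\ge\lambda^{d-1+\varepsilon}$ for some $\varepsilon>0$ and all large $\lambda$ whenever $\Gamma$ is uniformly non-flat, whatever the dimension of $\omega$. When the limit is infinite we determine $N(\lambda)$ up to constant factors only.

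The proof moves the problem from the boundary into the domain. Let $G$ be the Green function with pole $o$. We show that $N(\lambda)/\lambda^{d-1}$ is comparable with the integral of $|\nabla G|^{d-1}$ over the level set $\{G=1/\lambda\}$. The refined Kato inequality for harmonic functions, in the form due to Stein and Weiss \cite{SW}, makes a power of this integral a convex function of the level. This is a variant of the monotonicity formulas of Colding \cite{Col} and of Agostiniani and Mazzieri \cite{AM}. So the integral either tends to infinity or stays bounded. In the second case $\Gamma$ splits, up to an $\omega$-null set, into a rectifiable part and a part on which $\theta=0$. We treat the first part by comparison with Lipschitz domains and show that the second part contributes $o(\lambda^{d-1})$ eigenvalues. The parts are put together by the perturbation method of Birman and Solomyak \cite{BS}, which was applied to rectifiable measures in \cite{RT}.

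\section{Background material}\label{S2}

In this section we collect the facts on NTA domains that we need and define the operator. Throughout, $d\ge3$, all functions are real-valued, and $\Omega\subset\R^d$ is a bounded connected open set with boundary $\Gamma$ and diameter $D$. We write $\delta(x)=\dist(x,\Gamma)$.

We assume that $\Omega$ is an {\bf NTA domain} in the sense of \cite{JK}. This consists of two conditions. First, there is a $c_0>0$ such that for all $\xi\in\Gamma$ and $r\in(0,D]$ both $\Omega\cap B(\xi,r)$ and $B(\xi,r)\setminus\overline\Omega$ contain a ball of radius $c_0r$. We denote the centre of the first ball by $A(\xi,r)$. Secondly, any $x,y\in\Omega$ with $|x-y|\le K\min(\delta(x),\delta(y))$ can be joined by a Harnack chain whose length is bounded in terms of $K$.

For $a>1$ and $\xi\in\Gamma$ define the approach region
\[
\gamma_a(\xi)=\{x\in\Omega:|x-\xi|<a\,\delta(x)\}.
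\]
Joining the points $A(\xi,2^{-k}|x-\xi|)$ by Harnack chains gives the following {\bf curve property}. For every $a>1$ there is an $a'>1$ such that each $x\in\gamma_a(\xi)$ is joined to $\xi$ by a curve in $\gamma_{a'}(\xi)$ of length at most $a'|x-\xi|$.

Fix $o\in\Omega$ and set $r_0=\delta(o)/2$. Let $\omega$ be the harmonic measure and $G$ the Green function with pole $o$. We extend $G$ by zero. Then $G$ is continuous on $\R^d\setminus\{o\}$ and $\Delta G=\omega$ there. Define
\[
g(\xi,r)=r^{2-d}\,\omega(B(\xi,r)).
\]
The positive constants $c$ and $C$, and those implicit in $\asymp$, may depend on $\Omega$, on $o$ and on fixed parameters such as $a$. The next proposition is due to Jerison and Kenig, see \cite{JK} Sections 4--6.

\begin{prop}\label{JK}
\mbox{}
\begin{enumerate}
\item $0<\omega(B(\xi,2r))\le C\,\omega(B(\xi,r))$ for all $\xi\in\Gamma$ and $r>0$.
\item There is an $\alpha\in(0,1)$ such that $g(\xi,s)\le C(s/r)^\alpha g(\xi,r)$ for all $\xi\in\Gamma$ and $0<s\le r\le D$.
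\item $G(x)\asymp g(\xi,|x-\xi|)$ for all $x\in\gamma_a(\xi)$ with $|x-\xi|\le r_0$.
\item If $h\ge0$ is harmonic on $\Omega$, then $\omega\{\xi:\sup_{\gamma_a(\xi)}h>s\}\le C\,h(o)/s$ for all $s>0$.
\item If a harmonic function on $\Omega$ is non-tangentially bounded at $\omega$-a.e.\ point of $\Gamma$, then it has a non-tangential limit at $\omega$-a.e.\ point.
\end{enumerate}
\end{prop}

Let $r\le r_0$ and $x\in\Omega\cap B(\xi,r)$. Apply (a)--(c) at a boundary point nearest to $x$ and use the interior gradient estimate. This gives
\begin{equation}\label{Gbounds}
G(x)\le C\Big(\frac{\delta(x)}r\Big)^{\alpha}g(\xi,r)
\quad\text{and}\quad
|\nabla G(x)|\le C\,\frac{G(x)}{\delta(x)} .
\end{equation}

\begin{lemma}\label{poincare}
Let $B=B(\xi,r)$ with $\xi\in\Gamma$ and $r\le D/2$. Let $u$ be Lipschitz on $B$ and let $u_B$ be its average with respect to Lebesgue measure. Then
\[
\int_B|u-u_B|^2\,d\omega\le C\,g(\xi,r)\int_B|\nabla u|^2 .
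\]
\end{lemma}

\begin{proof}
One has $|u-u_B|\le C\,T|\nabla u|$ on $B$, where $Tf(x)=\int_B|x-y|^{1-d}f(y)\,dy$. Consider $T$ as an operator from $L_2(B)$ into $L_2(B,\omega)$. The kernel of $TT^*$ is at most $C|x-y|^{2-d}$. For all $x\in B\cap\Gamma$, Proposition~\ref{JK}(a) and (b) give
\[
\int_B|x-y|^{2-d}\,d\omega(y)\le C\sum_{k\ge0}g(x,2^{1-k}r)\le C\,g(\xi,r).
\]
The lemma follows from Schur's test.
\end{proof}

By a theorem of Jones \cite{Jon} there is a linear extension operator $u\mapsto\tilde u$ which is bounded from $W^{1,2}(\Omega)$ into $W^{1,2}(\R^d)$ and preserves Lipschitz continuity. Hence $\Lip(\overline\Omega)$ is dense in $W^{1,2}(\Omega)$, the embedding of $W^{1,2}(\Omega)$ into $L_2(\Omega)$ is compact and Poincar\'e's inequality holds on $\Omega$. Cover $\Gamma$ by balls of small radius $r$ with bounded overlap. Lemma~\ref{poincare} gives
\[
\int_\Gamma u^2\,d\omega\le C\,r^\alpha\int_{\R^d}|\nabla\tilde u|^2+C_r\int_{B(o,2D)}\tilde u^2
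\]
for all $u\in\Lip(\overline\Omega)$. So the restriction to $\Gamma$ extends to a compact operator $\Tr\colon W^{1,2}(\Omega)\to L_2(\Gamma,\omega)$ with dense range.

Set $\ga(u,v)=\int_\Omega\nabla u\cdot\nabla v$ and $\ga(u)=\ga(u,u)$. By Poincar\'e's inequality, $\ga(u)+\|\Tr u\|^2$ is equivalent to the square of the norm of $W^{1,2}(\Omega)$. The {\bf Dirichlet-to-Neumann operator} $\cn$ is the operator associated with $(\ga,\Tr)$ in the sense of \cite{AE}. That is, $\cn\varphi=\psi$ if and only if there is a $u\in W^{1,2}(\Omega)$ with $\Tr u=\varphi$ and
\[
\ga(u,v)=\int_\Gamma\psi\,\Tr v\,d\omega\quad\text{for all }v\in W^{1,2}(\Omega).
\]
It is self-adjoint and non-negative, and it has compact resolvent. We denote by $N(\lambda)$ the number of its eigenvalues less than $\lambda$, counted with multiplicity.

The index $\ind q$ of a quadratic form $q$ is the supremum of the dimensions of the subspaces on which $q$ is negative definite. It satisfies $\ind(q_1+q_2)\le\ind q_1+\ind q_2$ and it is additive on direct sums. Restriction to a subspace of codimension $m$ lowers it by at most $m$. For a bounded domain $O$ and a finite measure $\mu$ on $\overline O$, let $n(\lambda;O,\mu)$ be the index of
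\[
u\mapsto\int_O|\nabla u|^2-\lambda\int u^2\,d\mu
\]
on $\Lip(\overline O)$. By the min-max principle, Dirichlet's principle and density,
\[
N(\lambda)=n(\lambda;\Omega,\omega).
\]
In this notation Rozenblum's theorem \cite{Roz} reads as follows.

\begin{thm}\label{roz}
Let $O$ be a bounded Lipschitz domain and let $0\le\rho\in L_\infty(\partial O,\sigma)$. Then
\[
\lim_{\lambda\to\infty}\lambda^{1-d}\,n(\lambda;O,\rho\,\sigma)=c_d\int_{\partial O}\rho^{d-1}\,d\sigma .
\]
\end{thm}

\section{Level sets of the Green function}\label{S3}

In this section we introduce the quantity which will turn out to be the Weyl coefficient. For $t>0$ the set $\Omega_t=\{G>t\}$ is a relatively compact subdomain of $\Omega$ with Green function $(G-t)^+$. Let $\omega_t$ be its harmonic measure with pole $o$. Then $\omega_t=\Delta(G-t)^+$ away from $o$. Hence these probability measures depend weakly continuously on $t$. For a regular value $t$ one has $d\omega_t=|\nabla G|\,d\sigma$ on $\{G=t\}$. By the coarea formula,
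\begin{equation}\label{coarea}
\int_0^\infty\chi(t)\int v\,d\omega_t\,dt=\int_\Omega\chi(G)\,v\,|\nabla G|^2
\end{equation}
for all bounded measurable $\chi$ with compact support in $(0,\infty)$ and all continuous $v$.

Suppose that $v$ is continuous and subharmonic on $\{a<G<b\}$. Since $\Delta\chi(G)=\chi''(G)|\nabla G|^2$, it follows that
\begin{equation}\label{second}
\int_a^b\chi''(t)\int v\,d\omega_t\,dt=\int\chi(G)\,d(\Delta v)
\end{equation}
for all $\chi\in C_c^\infty(a,b)$. In particular $t\mapsto\int v\,d\omega_t$ is convex on $(a,b)$.

Define
\[
I(t)=\int|\nabla G|^{d-2}\,d\omega_t,\qquad p=d-1,\qquad w=|\nabla G|^{\frac{d-2}{d-1}} .
\]
Thus $I(t)=\int w^p\,d\omega_t$. Stein and Weiss \cite{SW} proved that $|\nabla U|^{(d-2)/(d-1)}$ is subharmonic for every harmonic function $U$. So $w$ and $w^p$ are subharmonic on $\Omega\setminus\{o\}$, and $I$ is convex.

Let $s_d$ be the area of the unit sphere in $\R^d$ and let $\kappa=1/((d-2)s_d)$. Write $G(x)=\kappa|x-o|^{2-d}-H(x)$ with $H$ harmonic on $\Omega$, and set $\tau=H(o)>0$. The {\bf harmonic radius} $R$ of $\Omega$ at $o$ is defined by $\tau=\kappa R^{2-d}$. Finally, put $\beta=(d-2)s_d^{1/(d-1)}$.

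\begin{prop}\label{monotone}
The function $t\mapsto I(t)^{1/p}-\beta(t+\tau)$ is convex, non-increasing and non-negative on $(0,\infty)$. Consequently $I(0):=\lim_{t\downarrow0}I(t)$ exists in $(0,\infty]$ and
\[
I(0)\ge(s_dR^{d-1})^{2-d}.
\]
Equality holds if and only if $\Omega=B(o,R)$.
\end{prop}

\begin{proof}
Write $J=I^{1/p}$. Let $0<a<b$ and let $\ell$ be an affine function with $\ell(a)>J(a)$ and $\ell(b)>J(b)$. The function
\[
\frac{w^p}{\ell(G)^{p-1}}=\sup_{s\ge0}\Big(p\,s^{p-1}w-(p-1)\,s^p\,\ell(G)\Big)
\]
is continuous and subharmonic on $\{a<G<b\}$. Hence $I/\ell^{p-1}$ is convex on $[a,b]$. It is at most $\ell$ at the end points and therefore on the whole interval. So $J\le\ell$ on $[a,b]$, which proves that $J$ is convex.

Take $o=0$. As $x\to0$ one has $|\nabla G(x)|=s_d^{-1}|x|^{1-d}(1+O(|x|^{d-1}))$. Hence
\begin{equation}\label{pole}
w(x)=\beta\,\kappa\,|x|^{2-d}+O(|x|)=\beta\,(G(x)+\tau)+O(|x|).
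\end{equation}
So the convex function $J(t)-\beta(t+\tau)$ tends to $0$ as $t\to\infty$. It is therefore non-increasing and non-negative. Since $(\beta\tau)^p=(s_dR^{d-1})^{2-d}$, the inequality follows. It is an equality for the ball.

Conversely, suppose that equality holds. Then $J(t)=\beta(t+\tau)$ for all $t$. Set $q=w/(G+\tau)$ and $v=(G+\tau)q^p$. The function $v$ is subharmonic and $\int v\,d\omega_t=\beta^p(t+\tau)$. By \eqref{second} it is harmonic on $\Omega\setminus\{0\}$. On a small punctured ball around $0$ the function $w$ is smooth and positive, and
\[
0=\Delta v=p\,q^{p-1}\Delta w+p(p-1)(G+\tau)\,q^{p-2}|\nabla q|^2 .
\]
Hence $q$ is constant there, and $q=\beta$ by \eqref{pole}. This means that the function $f=((G+\tau)/\kappa)^{1/(2-d)}$ satisfies $|\nabla f|=1$ on the punctured ball. Since $f(0)=0$, one has $f(x)\le|x|$. For small $x$ the integral curve of $-\nabla f$ which starts at $x$ reaches $0$ and has length $f(x)$. So $f(x)=|x|$ near $0$. By analyticity $G(x)=\kappa(|x|^{2-d}-R^{2-d})$ on $\Omega$. Since $G$ vanishes on $\Gamma$, we conclude that $\Omega=B(0,R)$.
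\end{proof}

\section{The order of growth}\label{S4}

We next compare $N$ with $I$. Both will be compared with the number of balls in a covering of $\Gamma$ which is adapted to $\omega$. In this section $t>0$ is small.

For $\xi\in\Gamma$ let $r_t(\xi)$ be the smallest number $r\in\{D,D/2,D/4,\ldots\}$ with $g(\xi,r)\ge t$. By Proposition~\ref{JK}(a) and (b) there is an $m>0$ with $c\,r^m\le g(\xi,r)\le C\,r^\alpha$ for all $r\le D$. Hence $r_t$ is a well defined Borel function, it is bounded below for each $t$, and $r_t\to0$ uniformly as $t\downarrow0$. The same two properties give
\begin{equation}\label{scale}
g(\xi,r)\asymp t\quad\Longleftrightarrow\quad r\asymp r_t(\xi)\qquad(0<r\le D),
\end{equation}
where the constants on either side control those on the other.

Fix $K\ge1$. Suppose that $B(\xi,Kr_t(\xi))$ meets $B(\eta,Kr_t(\eta))$ and that $r_t(\eta)\le r_t(\xi)$. Then $g(\eta,r_t(\xi))\asymp g(\xi,r_t(\xi))\asymp t$ by doubling. So $r_t(\eta)\asymp r_t(\xi)$.

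By Vitali's lemma there are disjoint balls $B_i=B(\xi_i,r_i)$, $1\le i\le\nu(t)$, with $\xi_i\in\Gamma$ and $r_i=r_t(\xi_i)$, such that the balls $5B_i$ cover $\Gamma$. By the previous paragraph, for each fixed $K$ the balls $KB_i$ have bounded overlap, uniformly in $t$. Set
\[
\theta_t(\xi)=\frac t{r_t(\xi)}\qquad\text{and}\qquad P(t)=\int_\Gamma\theta_t^{d-2}\,d\omega .
\]
Since $\omega(B_i)\asymp t\,r_i^{d-2}$, one has
\begin{equation}\label{count}
\int_{B_i}\theta_t^{d-2}\,d\omega\asymp\int_{5B_i}\theta_t^{d-2}\,d\omega\asymp t^{d-1}
\qquad\text{and}\qquad P(t)\asymp t^{d-1}\nu(t).
\end{equation}
Moreover $P(Kt)\asymp P(t)$ by \eqref{scale}. From $t\le g(\xi,r_t(\xi))$ we obtain
\begin{equation}\label{thetat}
\theta_t\le M\qquad\text{and}\qquad\limsup_{t\downarrow0}\theta_t\le v_{d-1}\,\theta .
\end{equation}

For $u\in\Lip(\overline\Omega)$ let $u_i$ be the average of $\tilde u$ over $5B_i$. Lemma~\ref{poincare}, the bounded overlap and Poincar\'e's inequality give
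\begin{equation}\label{sumpoincare}
\sum_i\int_{5B_i}|u-u_i|^2\,d\omega\le C\,t\,\ga(u)\qquad\text{if }\int_\Omega u=0 .
\end{equation}

The first estimate in the next proposition is the counterpart for eigenvalues of the heat kernel bounds in \cite{KM}.

\begin{prop}\label{order}
For large $\lambda$ and small $t$ one has
\[
N(\lambda)\asymp\lambda^{d-1}P(1/\lambda)\qquad\text{and}\qquad P(t)\asymp I(t).
\]
\end{prop}

\begin{proof}
The functions $\varphi_i(x)=(1-|x-\xi_i|/r_i)^+$ vanish outside the disjoint balls $B_i$. They satisfy $\ga(\varphi_i)\le C\,r_i^{d-2}$ and $\int\varphi_i^2\,d\omega\ge c\,t\,r_i^{d-2}$. Hence $N(C/t)\ge\nu(t)$. On the subspace where $\int_\Omega u=0$ and all $u_i$ vanish, \eqref{sumpoincare} gives $\int u^2\,d\omega\le C\,t\,\ga(u)$. Hence $N(c/t)\le\nu(t)+1$. Together with \eqref{count} this proves the first estimate.

For $\xi\in\Gamma$ let $m_{t,\xi}$ be the measure on $\gamma_2(\xi)\cap\{t<G<2t\}$ given by
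\[
dm_{t,\xi}(x)=\frac{|\nabla G(x)|^2}{t\,\omega(B(x,2\delta(x)))}\,dx .
\]
Note that $x\in\gamma_2(\xi)$ if and only if $\xi\in B(x,2\delta(x))$. So \eqref{coarea} and Fubini's theorem give
\begin{equation}\label{fubini}
\frac1t\int_t^{2t}I(s)\,ds=\frac1t\int_{\{t<G<2t\}}|\nabla G|^d=\int_\Gamma\int|\nabla G|^{d-2}\,dm_{t,\xi}\,d\omega(\xi).
\end{equation}
Let $x\in\gamma_2(\xi)$ with $t<G(x)<2t$. Then $|x-\xi|\le r_0$, since $t$ is small. By Proposition~\ref{JK}, \eqref{scale} and \eqref{Gbounds},
\begin{equation}\label{support}
|x-\xi|\asymp\delta(x)\asymp r_t(\xi),\quad
\omega(B(x,2\delta(x)))\asymp t\,r_t(\xi)^{d-2},\quad
|\nabla G(x)|\le C\,\theta_t(\xi).
\end{equation}
Hence $m_{t,\xi}$ has total mass at most $C$, and the quantity in \eqref{fubini} is at most $C\,P(t)$.

For the reverse inequality let $f=\min((G-t)^+,t)$. By Proposition~\ref{JK} we can fix $K$ so large that $G\ge2t$ on the ball with centre $A(\xi_i,Kr_i)$ and radius $c_0Kr_i/2$. Then $f=t$ on this ball, while $f=0$ on a ball of radius $c_0Kr_i$ in $KB_i\setminus\overline\Omega$. Poincar\'e's inequality in $W^{1,d}(KB_i)$ gives $t^d\le C\int_{KB_i}|\nabla f|^d$. Summing over $i$ shows that the quantity in \eqref{fubini} is at least $c\,t^{d-1}\nu(t)$. Thus it is comparable with $P(t)$.

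Finally, Proposition~\ref{monotone} gives $I(s)^{1/p}\le I(t)^{1/p}+\beta s\le2I(t)^{1/p}$ if $t\le s\le\tau$. Therefore $c\,P(t)\le I(t)\le C\,P(t/2)\le C\,P(t)$.
\end{proof}

\section{Tangent planes}\label{S5}

This section describes the boundary in the case $I(0)<\infty$. We start with a maximal inequality. Define
\[
F_a(\xi)=\sup\{|\nabla G(x)|:x\in\gamma_a(\xi),\ |x-\xi|\le r_0\}.
\]

\begin{prop}\label{maximal}
The following conditions are equivalent.
\begin{itemize}
\item[{\rm(i)}] $I(0)<\infty$.
\item[{\rm(ii)}] $\int_\Gamma F_a^{d-2}\,d\omega<\infty$ for all $a>1$.
\item[{\rm(iii)}] $\int_\Gamma M^{d-2}\,d\omega<\infty$.
\end{itemize}
\end{prop}

\begin{proof}
`(i)$\Rightarrow$(ii)'. Let $B_0=B(o,r_0/2)$ and choose $K$ such that $w<KG$ on $\partial B_0$. Set $v=(w-KG)^+$ on $\Omega\setminus B_0$ and $v=0$ on $B_0$. Then $v$ is continuous and subharmonic on $\Omega$, and $\int v^p\,d\omega_t\le I(t)$.

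Let $s>0$. The harmonic functions on $\Omega_t$ with boundary values $(v-s)^+$ increase as $t\downarrow0$ and are bounded at $o$. So they converge to a harmonic majorant $h_s$ of $(v-s)^+$, with
\[
h_s(o)=\lim_{t\downarrow0}\int(v-s)^+\,d\omega_t .
\]
Write $v^*(\xi)=\sup_{\gamma_a(\xi)}v$. Proposition~\ref{JK}(d) gives $\omega\{v^*>2s\}\le C\,h_s(o)/s$. Since $p>1$, monotone convergence yields
\[
\int_\Gamma(v^*)^p\,d\omega\le C\lim_{t\downarrow0}\int\!\!\int_0^\infty s^{p-2}(v-s)^+\,ds\,d\omega_t\le C\,I(0).
\]
As $G$ is bounded outside $B_0$, one has $F_a^{d-2}\le C(1+(v^*)^p)$.

`(ii)$\Rightarrow$(iii)'. Integrate $\nabla G$ along a curve from $\xi$ to $A(\xi,r)$ given by the curve property. For small $r$ and a fixed $a$ this gives
\[
g(\xi,r)\le C\,G(A(\xi,r))\le C\,r\,F_a(\xi).
\]
Hence $M\le C(1+F_a)$.

`(iii)$\Rightarrow$(i)'. This follows from \eqref{thetat} and Proposition~\ref{order}.
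\end{proof}

\begin{lemma}\label{tangent}
Let $\xi\in\Gamma$. Suppose that $M(\xi)<\infty$ and that $\nabla G$ has the non-tangential limit $\zeta$ at $\xi$. Then $\theta(\xi)=|\zeta|$ and the upper limit in \eqref{densities} is a limit. If $\zeta\ne0$, then also the following hold.
\begin{enumerate}
\item For every $\varepsilon\in(0,1)$ there is an $r>0$ such that the cone
\[
\{x\in B(\xi,r):\zeta\cdot(x-\xi)>\varepsilon\,|\zeta|\,|x-\xi|\}
\]
is contained in $\Omega$ and its reflection in $\xi$ is disjoint from $\overline\Omega$.
\item The total mass of $m_{t,\xi}$ tends to $1$ as $t\downarrow0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\xi=0$. By the curve property, for every $a>1$,
\begin{equation}\label{taylor}
G(x)=\zeta\cdot x+o(|x|)\qquad\text{as }x\to0\text{ in }\gamma_a(0).
\end{equation}
If $\zeta=0$, then $g(0,r)\asymp G(A(0,r))=o(r)$ and $\theta(0)=0$. From now on let $\zeta\ne0$.

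Let $\eta\in(0,1/4)$ and $x\in\overline\Omega\setminus\{0\}$. If $\delta(x)\ge\eta|x|$, set $x^*=x$. Otherwise set $x^*=A(y,\eta|x|)$, where $y\in\Gamma$ is nearest to $x$. Then $|x^*-x|\le2\eta|x|$ and $x^*\in\gamma_a(0)$ for an $a$ which does not depend on $x$. Since $G(x^*)>0$ and $\eta$ is arbitrary, \eqref{taylor} implies
\begin{equation}\label{oneside}
\liminf_{\overline\Omega\ni x\to0}\frac{\zeta\cdot x}{|x|}\ge0 .
\end{equation}
If $x\in\Gamma$, then $\delta(x^*)\le\eta|x|$, and \eqref{Gbounds} gives $G(x^*)\le C\,\eta^\alpha M(0)\,|x|$. Using \eqref{taylor} again we obtain
\begin{equation}\label{flat}
\lim_{\Gamma\ni x\to0}\frac{\zeta\cdot x}{|x|}=0 .
\end{equation}
For small $r$ the reflected cone in (a) misses $\overline\Omega$ by \eqref{oneside}, and the cone itself misses $\Gamma$ by \eqref{flat}. We may assume that $\varepsilon<c_0/2$. Apply \eqref{oneside} to the points of $B(A(0,s),c_0s)$. It follows that the cone contains $A(0,s)$ for small $s$. Being connected, it lies in $\Omega$. This proves (a).

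By (a) and \eqref{taylor}, $G(ry)/r\to(\zeta\cdot y)^+$ for a.e.\ $y$ as $r\downarrow0$. These functions are locally uniformly bounded, by \eqref{Gbounds} and because $M(0)<\infty$. Taking Laplacians, we find that the measures $E\mapsto r^{1-d}\omega(rE)$ converge vaguely to $|\zeta|$ times the surface measure on $\zeta^\perp$. This gives the statement on $\theta(0)$. It also shows that $r_t(0)\asymp t$, with constants depending on the point.

The substitution $x=ty$ shows that the mass of $m_{t,0}$ is the integral of
\[
\frac{|\nabla G(ty)|^2}{t^{1-d}\,\omega(B(ty,2\delta(ty)))}
\]
over the set where $|y|<2\delta(ty)/t$ and $1<G(ty)/t<2$. By \eqref{support} these sets, and the integrands on them, are bounded uniformly in $t$. Write $s=\zeta\cdot y/|\zeta|$. If $s<0$, then $y$ is eventually outside the set. If $s>0$, then $\delta(ty)/t\to s$ by (a), the numerator tends to $|\zeta|^2$ and the denominator tends to $|\zeta|\,v_{d-1}(\sqrt3\,s)^{d-1}$. The section of the cone $\{|y|<2s\}$ at height $s$ has measure $v_{d-1}(\sqrt3\,s)^{d-1}$. By dominated convergence the mass tends to $\int_{1/|\zeta|}^{2/|\zeta|}|\zeta|\,ds=1$.
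\end{proof}

\begin{cor}\label{identify}
Suppose that $I(0)<\infty$. Then the assumptions of Lemma~\ref{tangent} hold at $\omega$-a.e.\ $\xi\in\Gamma$, and
\[
I(0)=\int_\Gamma\theta^{d-2}\,d\omega .
\]
\end{cor}

\begin{proof}
The first statement follows from Proposition~\ref{maximal} and from Proposition~\ref{JK}(e) applied to the partial derivatives of $H$. By Lemma~\ref{tangent} and \eqref{support}, the inner integral on the right of \eqref{fubini} tends to $\theta(\xi)^{d-2}$ for $\omega$-a.e.\ $\xi$. It is bounded by $C\,F_2(\xi)^{d-2}$. Now let $t\downarrow0$ in \eqref{fubini}.
\end{proof}

\section{Weyl's law}\label{S6}

We now state the main result.

\begin{thm}\label{main}
Let $\Omega\subset\R^d$ be a bounded NTA domain with $d\ge3$. Let $o\in\Omega$ and let $R$ be the harmonic radius of $\Omega$ at $o$. Then the limit
\[
W=\lim_{\lambda\to\infty}\frac{N(\lambda)}{\lambda^{d-1}}
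\]
exists in $(0,\infty]$ and equals $c_d\,I(0)$. Moreover, the following hold.
\begin{enumerate}
\item $W<\infty$ if and only if $\int_\Gamma M^{d-2}\,d\omega<\infty$. In that case $W=c_d\int_\Gamma\theta^{d-2}\,d\omega$.
\item $W\ge c_d\,(s_dR^{d-1})^{2-d}$, with equality if and only if $\Omega=B(o,R)$.
\end{enumerate}
\end{thm}

The proof needs two lemmas. For a Borel set $E\subset\Gamma$ write $N_E(\lambda)=n(\lambda;\Omega,\omega|_E)$. The first lemma shows in particular that the set $\{\theta=0\}$ does not contribute to the leading term, whatever its harmonic measure.

\begin{lemma}\label{remainder}
Suppose that $I(0)<\infty$. Then there is a $C>0$ such that
\[
\limsup_{\lambda\to\infty}\lambda^{1-d}N_E(\lambda)\le C\int_E\theta^{d-2}\,d\omega
\]
for all Borel sets $E\subset\Gamma$.
\end{lemma}

\begin{proof}
Fix $\varepsilon\in(0,1)$ and consider the balls $B_i$ of Section~\ref{S4}. Call an index $i$ heavy if $\omega(E\cap5B_i)>\varepsilon\,\omega(5B_i)$. Let $\nu'(t)$ be the number of heavy indices and let $S_t$ be the union of the corresponding balls $B_i$. Let $u\in\Lip(\overline\Omega)$ satisfy $\int_\Omega u=0$ and $u_i=0$ for all heavy $i$. By \eqref{sumpoincare} and the bounded overlap,
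\begin{align*}
\int_Eu^2\,d\omega
&\le2\sum_i\int_{5B_i}|u-u_i|^2\,d\omega+2\varepsilon\sum_iu_i^2\,\omega(5B_i)\\
&\le C_1\,t\,\ga(u)+C_1\,\varepsilon\int_\Gamma u^2\,d\omega ,
\end{align*}
where we used $u_i^2\le2|u-u_i|^2+2u^2$. The constant $C_1$ does not depend on $E$, $\varepsilon$ or $t$. Choose $t=1/(2C_1\lambda)$. If in addition $\ga(u)<\lambda\int_Eu^2\,d\omega$, then $\ga(u)<2C_1\varepsilon\lambda\int_\Gamma u^2\,d\omega$. Therefore
\[
N_E(\lambda)\le1+\nu'(t)+N(2C_1\varepsilon\lambda).
\]
By Proposition~\ref{order} the last term is at most $C(\varepsilon\lambda)^{d-1}$ for large $\lambda$. By \eqref{count},
\[
t^{d-1}\nu'(t)\le C\int_{S_t}\theta_t^{d-2}\,d\omega .
\]
If $i$ is heavy and $\xi\in B_i\cap\Gamma$, then $\omega(E\cap B(\xi,6r_i))\ge c\,\varepsilon\,\omega(B(\xi,6r_i))$. By the density theorem for $\omega$, almost every $\xi\notin E$ thus lies outside $S_t$ for all small $t$. Hence \eqref{thetat}, Proposition~\ref{maximal} and Fatou's lemma give
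\[
\limsup_{t\downarrow0}t^{d-1}\nu'(t)\le C\int_E\theta^{d-2}\,d\omega .
\]
It remains to let $\varepsilon\downarrow0$.
\end{proof}

\begin{lemma}\label{good}
Suppose that $I(0)<\infty$ and let $\varepsilon>0$. Then there is a compact set $F\subset\Gamma$ such that $\int_{\Gamma\setminus F}\theta^{d-2}\,d\omega<\varepsilon$ and
\[
\lim_{\lambda\to\infty}\lambda^{1-d}N_F(\lambda)=c_d\int_F\theta^{d-2}\,d\omega .
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} For a unit vector $e$ and an integer $m\ge1$ let $V_{e,m}$ be the open cone $\{x\in B(0,1/m):x\cdot e>|x|/\sqrt2\}$. The set
\[
\Gamma_{e,m}=\{\xi\in\Gamma:\ \xi+V_{e,m}\subset\Omega\ \text{ and }\ (\xi-V_{e,m})\cap\overline\Omega=\emptyset\}
\]
is closed. By Lemma~\ref{tangent} and Corollary~\ref{identify}, countably many of these sets cover $\{\theta>0\}$ up to an $\omega$-null set. By inner regularity there are finitely many disjoint non-empty compact sets $F_j$ with the following properties. Each $F_j$ lies in some $\Gamma_{e,m}$ and has diameter at most $1/(10m)$. The function $M$ is bounded on $F=\bigcup_jF_j$. Finally, $\int_{\Gamma\setminus F}\theta^{d-2}\,d\omega<\varepsilon$.

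\medskip\noindent
{\bf Step 2.} Fix $j$ and set $\ell=1/(10m)$. Choose coordinates $x=(x',x_d)$ such that $0\in F_j$ and $e=e_d$. The cone conditions give $|\xi_d-\eta_d|\le|\xi'-\eta'|$ for all $\xi,\eta\in F_j$. So $F_j$ lies in the graphs of both $1$-Lipschitz functions
\[
\psi^+(x')=\min_{\xi\in F_j}(\xi_d+|x'-\xi'|),\qquad
\psi^-(x')=\max_{\xi\in F_j}(\xi_d-|x'-\xi'|).
\]
Let $Z_j=\{|x'|<2\ell,\ |x_d|<4\ell\}$ and $O_j^\pm=\{x\in Z_j:x_d>\psi^\pm(x')\}$. These are bounded Lipschitz domains with $F_j\subset Z_j\cap\partial O_j^\pm$. By the cone conditions,
\[
O_j^+\subset\Omega\cap Z_j\subset O_j^- .
\]
Since $M$ is bounded on $F_j$, one has $\omega|_{F_j}=\rho_j\,\sigma$ for a bounded function $\rho_j$ which vanishes outside $F_j$. A Lipschitz graph has density one at $\sigma$-a.e.\ point. So the differentiation theorem gives $\rho_j=\theta$ at $\omega$-a.e.\ point of $F_j$. Write $n_j^\pm(\lambda)=n(\lambda;O_j^\pm,\omega|_{F_j})$. Theorem~\ref{roz} gives
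\begin{equation}\label{pieces}
\lim_{\lambda\to\infty}\lambda^{1-d}\,n_j^\pm(\lambda)=c_d\int\rho_j^{d-1}\,d\sigma=c_d\int_{F_j}\theta^{d-2}\,d\omega .
\end{equation}

\medskip\noindent
{\bf Step 3.} Choose $\chi_j\in C_c^\infty(Z_j)$ with disjoint supports such that $0\le\chi_j\le1$ and $\chi_j=1$ on $F_j$. Let $\eta>0$. For all $u\in\Lip(\overline\Omega)$,
\[
\sum_j\int_{O_j^+}|\nabla(\chi_ju)|^2\le(1+\eta)\,\ga(u)+C_\eta\int_\Omega u^2 .
\]
The embedding of $W^{1,2}(\Omega)$ into $L_2(\Omega)$ is compact. Hence the right hand side is at most $(1+2\eta)\,\ga(u)$ on a subspace of finite codimension, which does not depend on $\lambda$. Also $\sum_j\int_{F_j}(\chi_ju)^2\,d\omega=\int_Fu^2\,d\omega$. Therefore
\[
N_F(\lambda)\le\sum_jn_j^+((1+2\eta)\lambda)+C_\eta' .
\]
In the other direction let $f_j\in\Lip(\overline{O_j^-})$ and $u=\sum_j\chi_jf_j\in\Lip(\overline\Omega)$. In the same way $\ga(u)\le(1+2\eta)\sum_j\int_{O_j^-}|\nabla f_j|^2$ for all tuples $(f_j)$ in a subspace of finite codimension. Hence
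\[
\sum_jn_j^-(\lambda)\le N_F((1+2\eta)\lambda)+C_\eta' .
\]
Now use \eqref{pieces} and let $\eta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $I(0)=\infty$, then $\lambda^{1-d}N(\lambda)\to\infty$ by Proposition~\ref{order}.

Suppose that $I(0)<\infty$. Let $\varepsilon>0$ and $\eta\in(0,1)$, and let $F$ be as in Lemma~\ref{good}. Write $\ga=(1-\eta)\ga+\eta\,\ga$. Monotonicity and subadditivity of the index give
\[
N_F(\lambda)\le N(\lambda)\le N_F\Big(\frac\lambda{1-\eta}\Big)+N_{\Gamma\setminus F}\Big(\frac\lambda\eta\Big).
\]
By Lemmas \ref{remainder} and \ref{good} and Corollary~\ref{identify}, all limit points of $\lambda^{1-d}N(\lambda)$ lie between
\[
c_d\,(I(0)-\varepsilon)\qquad\text{and}\qquad(1-\eta)^{1-d}c_d\,I(0)+C\,\eta^{1-d}\varepsilon .
\]
Let first $\varepsilon\downarrow0$ and then $\eta\downarrow0$. This proves that $W=c_d\,I(0)$.

Statement (a) now follows from Proposition~\ref{maximal} and Corollary~\ref{identify}, and Statement (b) from Proposition~\ref{monotone}.
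\end{proof}

\section{Some consequences}\label{S7}

We keep the assumptions of Theorem~\ref{main}. The first consequence is that growth of order $\lambda^{d-1}$ forces a rectifiable piece in the boundary.

\begin{cor}\label{wolff}
Suppose that $\theta=0$ $\omega$-almost everywhere, or that every Lipschitz graph has harmonic measure zero. Then $N(\lambda)/\lambda^{d-1}\to\infty$.
\end{cor}

\begin{proof}
If $W<\infty$, then $\omega\{\theta>0\}>0$ by Theorem~\ref{main}. By the proof of Lemma~\ref{good}, some Lipschitz graph then has positive harmonic measure.
\end{proof}

The corollary applies to the NTA snowflakes of \cite{Wol} and \cite{LVV} for which the lower local dimension of $\omega$ exceeds $d-1$ almost everywhere.

Under a quantitative assumption the exponent itself increases. We say that $\Gamma$ is {\bf uniformly non-flat} if there is an $\eta>0$ such that there are no $\xi\in\Gamma$ and $r\in(0,\eta)$ for which $\Gamma\cap B(\xi,r)$ lies within distance $\eta r$ of a hyperplane. Azzam \cite{Azz} proved a drop in the dimension of harmonic measure for Ahlfors regular boundaries under a condition of this type. No Ahlfors regularity is needed for the next result.

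\begin{thm}\label{nonflat}
Suppose that $\Gamma$ is uniformly non-flat. Then there is an $\varepsilon>0$ such that $N(\lambda)\ge\lambda^{d-1+\varepsilon}$ for all large $\lambda$.
\end{thm}

\begin{proof}
Let $\mu=\Delta(|\nabla G|^{d-2})$, which is a positive measure on $\Omega\setminus\{o\}$. Set
\[
Q_k(\xi,r)=\{x\in\Omega:|x-\xi|<kr,\ \delta(x)>r/k\}.
\]
We claim that there is a positive integer $k$ such that
\begin{equation}\label{claim}
\mu(Q_k(\xi,r))\ge k^{-1}g(\xi,r)^{d-2}\qquad\text{for all }\xi\in\Gamma\text{ and }r<r_0/k^2 .
\end{equation}
Otherwise choose for each $k$ a pair $(\xi_k,s_k)$ for which \eqref{claim} fails. Set $G_k(y)=G(\xi_k+s_ky)/g(\xi_k,s_k)$ and $\Gamma_k=(\Gamma-\xi_k)/s_k$. By \eqref{Gbounds} and doubling, on each ball the functions $G_k$ are eventually uniformly bounded and equicontinuous. So a subsequence converges locally uniformly to a continuous function $U\ge0$, which is harmonic on $\{U>0\}$. If $y_k\in\Gamma_k$ and $y_k\to y$, then $U(y)=0$. By Proposition~\ref{JK}(a) and (c), $U$ is positive at points arbitrarily close to $y$. Hence all limit points of the sets $\Gamma_k$, including $0$, lie in $\partial\{U>0\}$.

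By \eqref{Gbounds}, every compact subset of $\{U>0\}$ eventually lies in the rescaled set $(Q_k(\xi_k,s_k)-\xi_k)/s_k$. The mass of $\Delta(|\nabla G_k|^{d-2})$ on this set is $g(\xi_k,s_k)^{2-d}\mu(Q_k(\xi_k,s_k))$, which is less than $1/k$. So $|\nabla U|^{d-2}$ is harmonic on $\{U>0\}$. Write $|\nabla U|^{d-2}=f^p$, where $f$ is subharmonic by \cite{SW}. At the points where $\nabla U\neq0$,
\[
0=\Delta f^p\ge p(p-1)f^{p-2}|\nabla f|^2 .
\]
So $|\nabla U|$ is locally constant there, and then $2|\nabla^2U|^2=\Delta|\nabla U|^2=0$. On a component of $\{U>0\}$ the function $U$ is not constant, since it vanishes on the boundary. By analyticity it is affine on the component, and the component is a half-space. Thus $\partial\{U>0\}$ consists of one hyperplane or of two parallel hyperplanes. For some $s>0$ its intersection with $B(0,2s)$ lies in a single hyperplane. For large $k$ in the subsequence, $\Gamma_k\cap B(0,s)$ lies within distance $\eta s$ of this hyperplane. This contradiction proves \eqref{claim}.

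Apply \eqref{claim} to the balls $B_i$ of Section~\ref{S4}. The sets $Q_k(\xi_i,r_i)$ have bounded overlap and lie in $\{t/K<G<Kt\}$ for a fixed $K$. Let $I'$ be the right derivative of the convex function $I$. By \eqref{second}, \eqref{count} and Proposition~\ref{order},
\[
I'(Kt)-I'(t/K)\ge\mu\{t/K<G<Kt\}\ge c\,t^{d-2}\nu(t)\ge c\,\frac{I(t)}t
\]
for small $t$. Proposition~\ref{monotone} gives $I'\le p\,\beta\,I^{1-1/p}\le(p/\tau)\,I$, and Proposition~\ref{order} gives $I(Kt)\asymp I(t)\asymp I(t/K)$. Hence there is an $\varepsilon>0$ such that $-sI'(s)\ge2\varepsilon I(s)$ for all small $s$. Integration gives $I(s)\ge c\,s^{-2\varepsilon}$. The theorem follows from Proposition~\ref{order}.
\end{proof}

Next we consider boundaries of finite area. If the surface measure is Ahlfors regular, then the maximal function can be dropped from the statement.

\begin{cor}\label{chordarc}
Suppose that $\sigma(\Gamma\cap B(\xi,r))\asymp r^{d-1}$ for all $\xi\in\Gamma$ and $r\le D$. Let $k=d\omega/d\sigma$ be the Poisson kernel. Then $W=c_d\int_\Gamma k^{d-1}\,d\sigma$, whether or not the integral is finite.
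\end{cor}

\begin{proof}
By \cite{DJ} the boundary is rectifiable and $\omega$ is absolutely continuous with respect to $\sigma$. So $\theta=k$ almost everywhere, and the formula holds if $W<\infty$. Conversely, let $k\in L_{d-1}(\Gamma,\sigma)$. The function $M$ is bounded by a multiple of the Hardy--Littlewood maximal function of $k$. Hence $\int M^{d-2}k\,d\sigma<\infty$ by H\"older's inequality, and $W<\infty$.
\end{proof}

By Dahlberg's theorem \cite{Dah} one has $k\in L_2$ on a Lipschitz domain. So $W$ is finite for all Lipschitz domains in $\R^3$. For $d\ge4$ it can be infinite on a polyhedron. Indeed, at distance $r$ from an edge with interior angle $\vartheta$ the kernel $k$ has order $r^{\pi/\vartheta-1}$, and this is not in $L_{d-1}$ if $\vartheta\ge\pi(d-1)/(d-2)$.

Our last consequence concerns the unweighted Steklov problem. Lewis and Vogel \cite{LV} constructed, for every $d\ge3$, bounded domains other than balls whose boundary is a quasisphere of finite area and for which $\omega=\sigma|_\Gamma/\sigma(\Gamma)$. These domains are NTA by \cite{JK}. For them the eigenvalues of $\cn$ are the usual Steklov eigenvalues multiplied by $\sigma(\Gamma)$.

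\begin{cor}\label{pseudo}
Suppose that $\sigma(\Gamma)<\infty$ and $\omega=\sigma|_\Gamma/\sigma(\Gamma)$. If $\Omega$ is not a ball, then $N(\lambda)/\lambda^{d-1}\to\infty$. In particular \eqref{weyl} fails for $\rho=1$.
\end{cor}

\begin{proof}
Suppose that $W<\infty$. A set of finite $\sigma$-measure has upper density at most one almost everywhere. So $\theta\le1/\sigma(\Gamma)$ almost everywhere and $W\le c_d\,\sigma(\Gamma)^{2-d}$. The harmonic radius is at most the radius of the ball with the same volume as $\Omega$, see \cite{BF}. Hence the isoperimetric inequality gives $\sigma(\Gamma)\ge s_dR^{d-1}$. So equality holds in Theorem~\ref{main}(b), and $\Omega$ is a ball.
\end{proof}

\end{document}
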